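\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dq}{/\!/}
\newcommand{\tS}{\widetilde{\Sigma}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Cfin}{\mathcal{C}^\dagger(\Sigma)}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\diam}{diam}

\title[Classification up to weak conjugacy]{Weak conjugacy, essential factors and quasi-morphisms for homeomorphisms of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify up to weak conjugacy the surface homeomorphisms that are isotopic to the identity and have positive translation length on the fine curve graph. On the torus, these are the maps whose rotation set has nonempty interior. Two such maps are weakly conjugate exactly when their essential factors are conjugate. In genus at least two, this happens exactly when no homogeneous quasi-morphism tells them apart.
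\end{abstract}

\maketitle

\section{Introduction}

\subsection{The classification problem}
Let $\Sigma$ be a closed, connected, orientable surface of positive genus, and let $G=\Homeo_0(\Sigma)$ carry the uniform topology. Two elements of $G$ are \emph{weakly conjugate} when no continuous conjugacy invariant with values in a Hausdorff space distinguishes them. We write $[f]$ for the class of $f$, and $G\dq G$ for the space of classes with its quotient topology.

Le Roux, Passeggi, Sambarino and Wolff~\cite{LPSW} asked for a complete set of continuous conjugacy invariants on $G$. On the circle, the rotation number suffices. They showed that on the torus the rotation set $\rho(f)$, taken modulo $\Z^2$, does not suffice, even when it has nonempty interior.

Their proof uses the fine curve graph $\Cfin$ of Bowden, Hensel and Webb~\cite{BHW}. Its vertices are the essential simple closed curves, not taken up to isotopy. Two curves are adjacent if they are disjoint or, on the torus, if they share at most one point. This graph is Gromov-hyperbolic. We denote its distance by $d$, and we set $|f|=\lim d(\alpha,f^n\alpha)/n$ for any vertex $\alpha$. The function $f\mapsto|f|$ is continuous~\cite[Theorem~3.4]{BHMMW}. It is positive exactly when $f$ is isotopic to a pseudo-Anosov map relative to some finite invariant set~\cite{BHMMW,GM}. On the torus, it is positive exactly when $\rho(f)$ has nonempty interior~\cite[Theorem~1.3]{BHMMW}.

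In this article we solve the classification problem on the whole open set $\{|f|>0\}$, in every genus and with no regularity assumption. We do not classify the maps with $|f|=0$.

\subsection{Essential factors}\label{ssec:IntroFactors}
We give $\Sigma$ a flat or hyperbolic metric and denote its universal cover by $\tS$. The lift $\tilde f$ of a map $f\in G$ is always chosen to commute with the deck transformations. A continuum $K\subset\tS$ is \emph{$f$-bounded} if $\sup_{n\in\Z}\diam\tilde f^n(K)<\infty$. We say that $f$ is \emph{reduced} if $|f|>0$ and every $f$-bounded continuum is a point.

When $|f|>0$, collapsing each maximal $f$-bounded continuum to a point gives back the surface $\Sigma$, and $f$ induces a reduced map on it. This map is defined up to conjugacy in $G$. It is the \emph{essential factor} of $f$, discovered by Garc\'ia-Sassi and Tal for the torus~\cite{GT1} and recently in all genera~\cite{GT2}. They proved that it is mixing, has dense periodic points, and has the same rotation set as $f$. It also has the same translation length, see Fanoni, Hensel and Le Roux~\cite{FHL}. We will show that the essential factor is exactly what continuous invariants remember about $f$.

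We also give explicit numerical invariants. Fix a countable set $\mathcal V$ of vertices such that every vertex is within distance $1$ of $\mathcal V$, for instance a countable $C^0$-dense family of curves. Set $\cW=\mathcal V\times\mathcal V$. Given $w=(x,y)\in\cW$, add to $\Cfin$, for every $h\in G$, a one-way \emph{shortcut} from $hx$ to $hy$ of length $d(x,y)/2$. Let $d_w(a,b)$ be the length of a shortest path from $a$ to $b$ in the new graph, and put
\[ |f|_w=\lim_{n\to\infty}\frac{d_w(\alpha,f^n\alpha)}{n}. \]
For $x=y$ we recover $|f|$. All the functions $|\cdot|_w$ are continuous conjugacy invariants (Lemma~\ref{lem:invariants}).

\begin{theorem}\label{thm:main}
Let $f,g\in G$, with $|f|>0$. The following are equivalent.
\begin{enumerate}
\item The maps $f$ and $g$ are weakly conjugate.
\item The closures of their conjugacy classes intersect.
\item We have $|g|>0$, and the essential factors of $f$ and $g$ are conjugate in $G$.
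\item We have $|f|_w=|g|_w$ for all $w\in\cW$ and, if $\Sigma=\T^2$, $\rho(f)=\rho(g)$.
\end{enumerate}
\end{theorem}

This makes precise the analogy with character varieties proposed in~\cite{LPSW}. Reduced maps play the part of semisimple matrices, the essential factor that of the semisimple part, and the functions $|\cdot|_w$ that of traces.

\subsection{Quasi-morphisms}
Homogeneous quasi-morphisms on $G$ are continuous conjugacy invariants, and they span an infinite dimensional space~\cite{BHW}. In higher genus they already carry all the information.

\begin{theorem}\label{thm:qm}
Let $f\in G$, with $|f|>0$, and let $\varphi$ be its essential factor.
\begin{enumerate}
\item Suppose $\Sigma$ has genus at least two. Then $f$ has positive stable commutator length. A map $g\in G$ is weakly conjugate to $f$ if and only if $q(g)=q(f)$ for every homogeneous quasi-morphism $q$ on $G$.
\item Suppose $\Sigma=\T^2$. Then $f$ has positive stable commutator length if and only if no positive power of $\varphi$ is conjugate in $G$ to its inverse. In this case, $g\in G$ is weakly conjugate to $f$ if and only if $\rho(g)=\rho(f)$ and $q(g)=q(f)$ for every homogeneous quasi-morphism $q$.
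\end{enumerate}
\end{theorem}

Positivity of stable commutator length was known for certain Thurston representatives of pseudo-Anosov classes, by Bowden, Hensel and Webb~\cite{BHW2}. Further examples and criteria are due to Choi~\cite{Choi}, and to Hensel and Le Roux~\cite{HL}, who showed that the axis of a torus homeomorphism in $\Cfin$ determines its rotation set up to scale.

\begin{remark}
The exception on the torus cannot be removed. Consider the shears $v(x,y)=(x,y+\sin^2\pi x)$ and $h(x,y)=(x+\sin^2\pi y,y)$. The translation by $(\frac12,\frac12)$ conjugates each of them to its inverse, so all homogeneous quasi-morphisms vanish on $v^nh^n$ and on $(vh)^n$. By~\cite[Theorem~1.4]{LPSW}, these two maps have the same rotation set, but they are not weakly conjugate for large $n$.
\end{remark}

\subsection{The space of weak conjugacy classes}
The same invariants give the topology of the quotient.

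\begin{theorem}\label{thm:conv}
Let $f\in G$, with $|f|>0$, and let $\varphi$ be its essential factor. For a sequence $(g_n)$ in $G$, the following are equivalent.
\begin{enumerate}
\item We have $[g_n]\to[f]$ in $G\dq G$.
\item We have $|g_n|_w\to|f|_w$ for all $w\in\cW$ and, if $\Sigma=\T^2$, $\rho(g_n)\to\rho(f)$.
\item There exist $h_n\in G$ such that $h_ng_nh_n^{-1}\to\varphi$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:Polish}
The open subset $\{[f]:|f|>0\}$ of $G\dq G$ is a Polish space. It is homeomorphic to the ordinary quotient of the set of reduced maps by conjugation.
\end{corollary}

\subsection{Dynamical consequences}
By Theorem~\ref{thm:main}, countably many continuous real functions classify reduced maps up to genuine topological conjugacy. In genus at least two, the coarse position of the forward orbit of one curve determines the essential factor. Indeed, if $|f|>0$ and $d(f^n\alpha,g^n\alpha)=o(n)$, then $|f|_w=|g|_w$ for all $w$.

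In~\cite[Corollary~1.6]{LPSW}, some open sets of maps without roots are constructed. We obtain a robust bound on roots near \emph{every} map with $|f|>0$.

\begin{corollary}\label{cor:roots}
If $|f|>0$, there exist $\varepsilon>0$ and a neighborhood $U$ of $[f]$ with the following property. If $[g]\in U$ and $h\in G$ commutes with a positive power of $g$, then $|h|=0$ or $|h|\geqslant\varepsilon$. In particular, $h^p=g^q$ with $p,q\geqslant1$ forces $p/q\leqslant|g|/\varepsilon$.
\end{corollary}

\section{Rigidity of essential factors}\label{sec:rigidity}

\subsection{Some generalities regarding the fine graph}
A curve disjoint from $h\alpha$ is disjoint from $h'\alpha$ for all $h'$ near $h$. Hence, for each vertex $\alpha$ and each $h\in G$,
\begin{equation}\label{eq:near}
d(h\alpha,h'\alpha)\leqslant2\quad\text{for all $h'$ in a neighborhood of $h$.}
\end{equation}
For $k\geqslant0$ we have $k|g|\leqslant d(\alpha,g^k\alpha)\leqslant k\,d(\alpha,g\alpha)$. So if $|g|>0$, the orbit $(g^k\alpha)_{k\in\Z}$ is a quasi-geodesic. Its constants depend only on a lower bound for $|g|$ and an upper bound for $d(\alpha,g\alpha)$.

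We use three standard facts about geodesic $\delta$-hyperbolic spaces, see~\cite{CDP,BH}. The first is the Morse lemma: two quasi-geodesic segments, rays or lines, whose endpoints are close or agree at infinity, are at bounded Hausdorff distance. The bound depends only on $\delta$, on their constants and on the distances between their finite endpoints. The second is the approximation of four points, and of the geodesics between them, by a tree. The third is that there is a constant $C_\delta$ such that
\begin{equation}\label{eq:min}
\text{every $g\in G$ moves some vertex by at most $|g|+C_\delta$.}
\end{equation}

On the torus, $\rho$ is continuous on the open set $\{|\cdot|>0\}$, by Misiurewicz and Ziemian~\cite{MZ}. For fixed $f$, the function $g\mapsto|g|\cdot\min(1,\operatorname{dist}(\rho(g),\rho(f)))$ is therefore a continuous conjugacy invariant on $G$. It follows that $\rho$ descends to a continuous map on $\{[f]:|f|>0\}$.

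\subsection{Outline of the proof}
We first show that a path has bounded lifts if it avoids two curves lying near the axis of $f$, far out in opposite directions. If $\varphi$ is reduced, we can apply this at many places along its axis, and ``bounded'' improves to ``small''. Consequently, homeomorphisms that move longer and longer pieces of the axis by a bounded amount have a convergent subsequence. We deduce that the stabilizer of the axis is virtually cyclic.

In Section~\ref{sec:invariants} we take shortcuts along long pieces of the axis of $\varphi$. If they shorten the translation length of $g$, then some conjugates of $g$ translate these pieces. Such conjugates accumulate on an element of the stabilizer, which the values of the invariants identify as $\varphi$.

\subsection{Needles}\label{ssec:needles}
In this paragraph and the next, we fix $f\in G$ with $|f|>0$. Let $P$ be a finite invariant set relative to which $f$ is isotopic to a pseudo-Anosov map $A$, with stretch factor $\lambda>1$. The invariant foliations of $A$ define a singular flat metric, which has cone angle $\pi$ only at points of $P$.

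Let $p\colon H\to\Sigma$ be the universal cover of the orbifold with a point of order two at each point of $P$, and let $\Gamma$ be its deck group. The map $p$ factors through $\tS$, and paths in $\Sigma$ can be lifted to $H$. The lifted flat distance $d_H$ makes $H$ a $\mathrm{CAT}(0)$ plane, on which $\Gamma$ acts properly and cocompactly.

For $x,y\in H$, let $d^s(x,y)$ be the infimum, over paths from $x$ to $y$, of the measure transverse to the unstable foliation. Define $d^u$ in the same way with the stable foliation. The word \emph{leaf} refers to the unstable foliation. We count the points of $P$, and their lifts, among the singular points, and we call a leaf \emph{regular} if it reaches no singular point. The following facts are classical~\cite{FLP,Strebel}.
\begin{itemize}
\item[(a)] The geodesic $[x,y]$ realizes both infima, and $\max(d^s,d^u)\leqslant d_H\leqslant d^s+d^u$.
\item[(b)] Regular leaves in $H$ are geodesic lines. Every point of $H$ is the origin of a geodesic ray along which $d^s$ vanishes.
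\item[(c)] No leaf segment has both ends singular, and every infinite half-leaf is dense in $\Sigma$.
\end{itemize}
An element $T\in\Gamma$ of infinite order translates a geodesic line. By (c), the transverse measure $\tau(T)$ of a period of this line is positive. By (a) and the triangle inequality,
\begin{equation}\label{eq:tau}
d^s(x,T^kx)\geqslant k\tau(T)\quad\text{for all }x\in H,\ k\geqslant1.
\end{equation}

Lifting the isotopy, we get lifts $\hat f$ and $\hat A$ to $H$ at bounded distance from each other. As in Handel's global shadowing~\cite{Handel}, summing a geometric series gives a constant $C_0$ such that for all $n\geqslant0$,
\begin{equation}\label{eq:stretch}
d^s(\hat f^nx,\hat f^ny)\leqslant\lambda^{-n}d^s(x,y)+C_0,\qquad
d^u(\hat f^nx,\hat f^ny)\geqslant\lambda^n\bigl(d^u(x,y)-C_0\bigr).
\end{equation}
All of this, and the three lemmas below, also hold with $f^{-1}$ in place of $f$ and the two foliations exchanged. We take the same $C_0$ for both versions.

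The \emph{width} of a path in $H$ is its diameter for $d^s$. A \emph{$(W,L)$-needle} is a path in $H$ of width at most $W$ whose endpoints are at $d_H$-distance at least $L$. The next lemma is a variant of the Target Lemma of~\cite{BHW2}, with needles in place of leaves.

\begin{lemma}\label{lem:cross}
For all $W,D>0$ there exists $L$ with the following property. If $c$ is a $(W,L)$-needle, and $a$ is a path in $H$ of diameter at most $D$ and width greater than $4W+6$, then $p(a)$ meets $p(c)$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $a_n,c_n$, where $c_n$ is a $(W,n)$-needle. We are free to move each of these paths by $\Gamma$. After passing to subpaths and to a subsequence, we may assume that all the $a_n$ lie in one ball $B$, and that their endpoints $x_n,y_n$ converge to points $x,y$ with $d^s(x,y)\geqslant4W+6$. Only countably many leaves are not regular. So some regular leaf $\ell$ crosses $[x,y]$ transversally at a point $m$ with $d^s(x,m)>2W+2$ and $d^s(y,m)>2W+2$.

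Let $\sigma_n$ be the geodesic joining the endpoints of $c_n$. It has length at least $n$ and transverse measure at most $W$. Hence it has a subsegment whose length tends to infinity and whose transverse measure tends to zero. Up to translation and extraction, these subsegments converge to a geodesic line along which $d^s$ vanishes. By (c), translates of this line pass arbitrarily close to $m$, and such translates converge to $\ell$. After translating the $c_n$ and extracting again, we may thus assume that $\sigma_n$ converges to $\ell$ uniformly on compact sets.

For large $n$, the endpoints of $\sigma_n$ are outside $B$, and $\sigma_n$ crosses $[x_n,y_n]$ transversally near $m$. By uniqueness of geodesics, there is no other intersection. Since $a_n$ is homotopic to $[x_n,y_n]$ within $B$, its algebraic intersection number with $\sigma_n$ is $\pm1$.

On the other hand, the loop formed by $c_n$ and $\sigma_n$ lies in the set
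\[ Z=\{z\in H: d^s(z,m)\leqslant2W+1\}. \]
The points $x_n$ and $y_n$ are outside $Z$, and by (b) each is joined to infinity outside $Z$. So the loop has winding number zero around both, and its intersection number with $a_n$ is zero. Therefore $a_n$ meets $c_n$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:long}
For all $W,B>0$ there exists $L$ such that the projection to $\tS$ of every $(W,L)$-needle has diameter greater than $B$.
\end{lemma}

\begin{proof}
Fix a path $a$ in $H$ of width greater than $4W+6$. Choose a finite cover $\Sigma'$ of $\Sigma$, of diameter so large that every closed ball of radius $B$ in $\Sigma'$ avoids the projection of some $\Gamma$-translate of $a$. Since $A$ is isotopic to the identity, it lifts to $\Sigma'$. The lift is pseudo-Anosov relative to the preimage of $P$, and gives the same foliated plane $H$. By Lemma~\ref{lem:cross} applied to $\Sigma'$, for large $L$ the projection of a $(W,L)$-needle meets the projections of all $\Gamma$-translates of $a$. So it lies in no ball of radius $B$.
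\end{proof}

We now follow needles along edges of the fine graph. This is in the spirit of Luo's argument for the infinite diameter of the curve graph, see~\cite{MM}.

\begin{lemma}\label{lem:step}
For all $W,L>0$ there exists $L'$ with the following property. If a vertex $\beta$ avoids the projection of some $(W,L')$-needle, then every vertex adjacent to $\beta$ avoids the projection of some $(4W+6,L)$-needle.
\end{lemma}

\begin{proof}
The elements of $\Gamma$ which move some point by at most $L+1$ fall into finitely many conjugacy classes. Choose $k\geqslant1$ such that $k\tau(T)>4W+6$ for all such elements $T$ of infinite order. Let $L'$ be given by Lemma~\ref{lem:cross} for $W$ and $D=2k(L+1)$. If $\beta$ is as in the statement, every path in $p^{-1}(\beta)$ of diameter at most $D$ has width at most $4W+6$.

Let $\beta'$ be adjacent to $\beta$, and choose $z\in\beta$ with $\beta\cap\beta'\subset\{z\}$. Lift the loop $\beta$, based at $z$, to a path $b$ from a point $x$ to a point $Tx$. Since $\beta$ is essential, $T\in\Gamma$ has infinite order. If $b$ stayed within distance $L+1$ of $x$, the concatenation of $b,Tb,\dots,T^{k-1}b$ would have diameter at most $D$, and width greater than $4W+6$ by~\eqref{eq:tau}. This is excluded.

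So we may stop $b$ when it first reaches distance $L+1$ from $x$, and then shorten it slightly at both ends. The resulting path has diameter at most $D$, hence it is a $(4W+6,L)$-needle. It projects into $\beta\smallsetminus\{z\}$, which is disjoint from $\beta'$.
\end{proof}

\begin{proposition}\label{prop:bounded}
For every vertex $\alpha$ and every integer $R\geqslant0$ there exist $N,M$ with the following property. Let $c$ be a path in $\Sigma$ which avoids some vertex within distance $R$ of $f^N\alpha$, and some vertex within distance $R$ of $f^{-N}\alpha$. Then the lifts of $c$ to $\tS$ have diameter at most $M$.
\end{proposition}

\begin{proof}
Put $W_0=C_0+1$ and $W_{i+1}=4W_i+6$. Let $L$ be given by Lemma~\ref{lem:cross} for $W_R$ and $D=4W_{R+1}+2$.

Choose a vertex $\alpha'$ disjoint from $\alpha$. By the version of~\eqref{eq:tau} for $d^u$, some path $b$ in $p^{-1}(\alpha')$ has endpoints at $d^u$-distance at least $C_0+1$. For large $N$, \eqref{eq:stretch} shows that $\hat f^Nb$ is a $(W_0,\lambda^N)$-needle, and its projection avoids $f^N\alpha$. We apply Lemma~\ref{lem:step} at most $R$ times. For all large $N$, every vertex within distance $R$ of $f^N\alpha$ then avoids the projection of a $(W_R,L)$-needle.

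We need one more step, because $c$ must itself avoid a needle. The proof of Lemma~\ref{lem:step} shows that a vertex avoiding the projection of a long enough $(W_R,L')$-needle \emph{contains} the projection of a $(W_{R+1},L'')$-needle, for any prescribed $L''$. Since $L$ may be increased at will by increasing $N$, we may take $L''$ to be given by Lemma~\ref{lem:cross} for $W_{R+1}$ and $D'=4W_{R+2}+2$. Thus, for large $N$, the path $c$ avoids the projection of a $(W_{R+1},L'')$-needle.

Let $\hat c$ be a lift of $c$ to $H$. By Lemma~\ref{lem:cross}, every subpath of $\hat c$ of diameter at most $D'$ has $d^s$-diameter at most $W_{R+2}$. The same argument with $f^{-1}$ gives the same bound for $d^u$. By (a), such a subpath has diameter at most $2W_{R+2}$. Hence $\hat c$ never reaches distance $2W_{R+2}+1$ from its origin. By cocompactness, its projection to $\tS$ has uniformly bounded diameter.
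\end{proof}

\subsection{Collapsing bounded continua}
The next result is due to Garc\'ia-Sassi and Tal~\cite{GT1,GT2}. We include a proof, since it follows quickly from Lemma~\ref{lem:long}. We use Moore's theorem in the following form~\cite[\S25]{Daverman}: the quotient map of an upper semicontinuous decomposition of a closed surface into cellular continua is a uniform limit of homeomorphisms.

\begin{proposition}\label{prop:factor}
The maximal $f$-bounded continua project to the fibers of a map $\pi\colon\Sigma\to\Sigma$ which is a uniform limit of elements of $G$. The map $\varphi$ defined by $\varphi\pi=\pi f$ is reduced, and is a limit of conjugates of $f$.
\end{proposition}

\begin{proof}
Choose $M_0$ such that subsets of $H$ of diameter at most $4C_0+4$ project to subsets of $\tS$ of diameter at most $M_0$. We claim that every $f$-bounded continuum $K$ has diameter at most $M_0$.

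Suppose not, and let $B$ bound the diameters of the iterates of $K$. For each $n$, a small neighborhood of $K$ contains a path $c$ of diameter greater than $M_0$ such that $\tilde f^{\pm n}(c)$ have diameter at most $B+1$. Lift $c$ to $H$, and stop it when it first reaches distance $2C_0+2$ from its origin. We get a path $b$ of diameter at most $4C_0+4$, whose endpoints are at distance at least $C_0+1$ for $d^u$ or for $d^s$. In the first case, $\hat f^nb$ is a $(5C_0+4,\lambda^n)$-needle, which contradicts Lemma~\ref{lem:long} for large $n$. The second case is symmetric. This proves the claim.

For $x\in\tS$, let $K(x)$ be the closure of the union of all $f$-bounded continua containing $x$. By the claim, it is $f$-bounded. These sets form a partition of $\tS$, invariant under $\tilde f$ and the deck group. The claim also shows that Hausdorff limits of $f$-bounded continua are $f$-bounded, so the partition is upper semicontinuous. Filling the holes of a continuum does not change its diameter, so $K(x)$ does not separate the plane, and is therefore cellular. No nontrivial deck transformation preserves a nonempty compact set, so $K(x)$ is disjoint from its translates.

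Thus Moore's theorem applies to the projected partition. We identify the quotient with $\Sigma$ through a homeomorphism close to the quotient map. The quotient map $\pi$ becomes a limit of homeomorphisms $h_n$ which are homotopic, hence isotopic, to the identity. The uniform distance between $h_nfh_n^{-1}$ and $\varphi$ equals that between $h_nf$ and $\varphi h_n$, which tends to zero. In particular $\varphi\in G$ and $|\varphi|=|f|>0$.

Finally, $\pi$ lifts to a map of $\tS$ at bounded distance from the identity, whose fibers are the sets $K(x)$. The preimage of a $\varphi$-bounded continuum is therefore an $f$-bounded continuum, and so lies in one fiber. Hence $\varphi$ is reduced.
\end{proof}

\subsection{From coarse estimates to uniform convergence}
The following proposition is the main step. It should be compared with the metric forms of weak proper discontinuity obtained by Choi~\cite{Choi} for pseudo-Anosov maps, and by Hensel and Le Roux~\cite{HL} on the torus.

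\begin{proposition}\label{prop:compact}
Let $\varphi,\psi$ be reduced, let $\alpha$ be a vertex, and let $R\geqslant0$. Let $(h_n)$ be a sequence in $G$ such that, for each $k\in\Z$,
\[ d(h_n\psi^k\alpha,\varphi^k\alpha)\leqslant R\quad\text{for all large }n. \]
Then a subsequence of $(h_n)$ converges in $G$.
\end{proposition}

\begin{proof}
The sequence $(h_n^{-1})$ satisfies the same hypothesis with $\varphi$ and $\psi$ exchanged. By Ascoli's theorem, it is thus enough to prove that $(h_n)$ is equicontinuous.

We may assume $R$ is an integer. Let $N,M$ be given by Proposition~\ref{prop:bounded} for $\varphi$, $\alpha$ and $R+1$, and let $\varepsilon>0$. There exists $L$ such that every continuum $K\subset\tS$ with $\diam\tilde\varphi^k(K)\leqslant M$ for all $|k|\leqslant L$ has diameter less than $\varepsilon$. Indeed, otherwise a Hausdorff limit of translates of counterexamples would be a $\varphi$-bounded continuum of diameter at least $\varepsilon$.

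Choose a vertex $\alpha'$ disjoint from $\alpha$. Let $\eta>0$ be smaller than the distance in $\Sigma$ between the sets $\psi^k\alpha$ and $\psi^k\alpha'$, for all $|k|\leqslant L+N$. Let $n$ be so large that the hypothesis holds for all these $k$, and let $c$ be a path of diameter less than $\eta$.

For each $|k|\leqslant L+N$, the path $c$ avoids $\psi^k\alpha$ or $\psi^k\alpha'$. So $h_nc$ avoids a vertex within distance $R+1$ of $\varphi^k\alpha$. It follows that Proposition~\ref{prop:bounded} applies to $\varphi^kh_nc$ for every $|k|\leqslant L$, and the lifts of these paths have diameter at most $M$. By the choice of $L$, the path $h_nc$ has diameter less than $\varepsilon$. The finitely many remaining $h_n$ are uniformly continuous, so the sequence is equicontinuous.
\end{proof}

\begin{corollary}\label{cor:closed}
If $\varphi$ and $\psi$ are reduced and $\varphi$ is a limit of conjugates of $\psi$, then $\varphi$ and $\psi$ are conjugate in $G$.
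\end{corollary}

\begin{proof}
Suppose $\psi_n=h_n\psi h_n^{-1}\to\varphi$, and fix a vertex $\alpha$. We have $|\psi_n|=|\psi|>0$. The distances $d(\alpha,\psi_n\alpha)$ are bounded by~\eqref{eq:near}, and $d(h_n\alpha,\psi_nh_n\alpha)=d(\alpha,\psi\alpha)$. So the $\psi_n$-orbits of $\alpha$ and of $h_n\alpha$ are quasi-geodesics with uniform constants and with the same endpoints. Their Hausdorff distance is bounded by some $R$ independent of $n$.

Multiplying $h_n$ on the right by a power of $\psi$ does not change $\psi_n$, so we may assume $d(h_n\alpha,\alpha)\leqslant R$. Then $d(h_n\psi^k\alpha,\psi_n^k\alpha)\leqslant R$ for all $k$. By~\eqref{eq:near}, Proposition~\ref{prop:compact} applies with $R+2$. Any limit $h$ of the $h_n$ satisfies $h\psi h^{-1}=\varphi$.
\end{proof}

\subsection{The stabilizer of the axis}
Let $\varphi$ be reduced. Fix a vertex $\alpha$, write $\alpha_k=\varphi^k\alpha$, and set
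\[ E(\varphi)=\Bigl\{h\in G:\ \sup_{k\in\Z}d(h\alpha_k,\alpha_k)<\infty\Bigr\}. \]
This is a subgroup of $G$. It contains every element which commutes with a positive power of $\varphi$.

We will use the two-dimensional case of the Hilbert--Smith conjecture: a locally compact group acting continuously and faithfully on a connected surface is a Lie group. See~\cite{MoZi}; it also follows from the three-dimensional case~\cite{Pardon}.

\begin{proposition}\label{prop:cyclic}
The subgroup $\langle\varphi\rangle$ has finite index in $E(\varphi)$.
\end{proposition}

\begin{proof}
Write $E=E(\varphi)$ and $E_R=\{h\in E:d(h\alpha,\alpha)\leqslant R\}$. For $h\in E$, the quasi-geodesics $(h\alpha_k)$ and $(\alpha_k)$ have the same constants and the same endpoints. By the Morse lemma, $E=\langle\varphi\rangle E_{R_0}$ for some $R_0$.

Let $h\in E_R$ and $k\geqslant0$. The distance from $h\alpha_k$ to the ray $(\alpha_j)_{j\geqslant0}$ is bounded in terms of $R$, and $|d(\alpha,h\alpha_k)-d(\alpha,\alpha_k)|\leqslant R$. So $h\alpha_k$ is at bounded distance from $\alpha_k$. The same holds for $k\leqslant0$. Hence there is $R'$, depending on $R$, such that
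\begin{equation}\label{eq:uniform}
d(h\alpha_k,\alpha_k)\leqslant R'\quad\text{for all }h\in E_R,\ k\in\Z.
\end{equation}
By Proposition~\ref{prop:compact} with $\psi=\varphi$, every sequence in $E_R$ has a convergent subsequence. The limit lies in $E$, by~\eqref{eq:uniform} and~\eqref{eq:near}. Thus $E_R$ is relatively compact in $E$. Since $E_2$ is a neighborhood of the identity in $E$, the group $E$ is locally compact, hence a Lie group. It remains to prove that $E$ is discrete, for then $E_{R_0}$ is finite.

Let $(u_t)$ be a one-parameter subgroup of $E$, parametrized so that $u_t\in E_2$ for $t\in[0,1]$. Lift it to a flow $(\tilde u_t)$ on $\tS$. By~\eqref{eq:uniform}, the maps $\varphi^ku_t\varphi^{-k}$, for $k\in\Z$ and $t\in[0,1]$, lie in a compact subset of $G$. We claim that their lifts
\[ v_{k,t}=\tilde\varphi^k\tilde u_t\tilde\varphi^{-k} \]
are at uniformly bounded distance from the identity. In genus at least two, this holds because the lift commuting with the deck group is unique and depends continuously on the map. On the torus, compactness bounds the oscillation of the function $v_{k,t}-\mathrm{id}$. The convex hull of its values contains $\rho(v_{k,t})=\rho(\tilde u_t)$, which stays in a bounded set. This proves the claim.

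Now $\tilde\varphi^k(\tilde u_tx)=v_{k,t}(\tilde\varphi^kx)$. So for every $x$, the continuum $\{\tilde u_tx:t\in[0,1]\}$ is $\varphi$-bounded, and is therefore a point. Every one-parameter subgroup of $E$ is thus trivial, and $E$ is discrete.
\end{proof}

\begin{corollary}\label{cor:unique}
Let $\varphi$ be reduced and let $m\geqslant1$.
\begin{enumerate}
\item Suppose $e\in G$ satisfies $e^m=\varphi^m$ and, if $\Sigma=\T^2$, $\rho(e)=\rho(\varphi)$. Then $e=\varphi$.
\item In genus at least two, $\varphi^m$ is not conjugate to $\varphi^{-m}$ in $G$.
\end{enumerate}
\end{corollary}

\begin{proof}
A periodic surface homeomorphism is conjugate to an isometry of a metric of constant curvature. So a finite order element of $G$ is trivial in genus at least two, and conjugate to a translation on the torus. In both cases, the group formed by the lifts of elements of $G$ commuting with the deck group is torsion-free.

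(1) On the torus, choose the lifts so that $\rho(\tilde e)=\rho(\tilde\varphi)$. In every genus we then have $\tilde e^m=\tilde\varphi^m$. Let $\Lambda$ be the group generated by $\tilde e$ and $\tilde\varphi$, together with $\Z^2$ in the case of the torus. Its center contains $\tilde\varphi^m$, and $\Z^2$ in the case of the torus. Since $e\in E(\varphi)$, Proposition~\ref{prop:cyclic} shows that the center has finite index. By Schur's theorem, the commutator subgroup of $\Lambda$ is finite, hence trivial. So $(\tilde e\tilde\varphi^{-1})^m=\mathrm{id}$, and $\tilde e=\tilde\varphi$.

(2) Suppose $h\varphi^mh^{-1}=\varphi^{-m}$. Then $h^2\in E(\varphi)$, so $h^{2a}\in\langle\varphi^m\rangle$ for some $a\geqslant1$. Conjugation by $h$ both fixes and inverts this element, which must then be trivial. So $h$ has finite order and $h=\mathrm{id}$. This gives $\varphi^{2m}=\mathrm{id}$, contradicting $|\varphi|>0$.
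\end{proof}

\section{Essential factors versus numerical invariants}\label{sec:invariants}

\subsection{Shortcuts and quasi-morphisms}
The functions $d_w$ of Paragraph~\ref{ssec:IntroFactors} are a variant of the counting functions of Fujiwara~\cite{Fujiwara} and Bestvina--Fujiwara~\cite{BF}, and the quasi-morphisms below are built as theirs are.

The function $d_w$ is $G$-invariant and satisfies the triangle inequality, though it need not be symmetric. We have $d/2\leqslant d_w\leqslant d$. Shortest paths exist, since all lengths are half-integers. By subadditivity, $|f|_w$ exists and equals $\inf_n d_w(\alpha,f^n\alpha)/n$. It is independent of $\alpha$ and invariant under conjugation, and $|f|_w\leqslant|f|$.

\begin{lemma}\label{lem:invariants}
For every $w\in\cW$, the function $|\cdot|_w$ is continuous, and
\[ q_w(f)=|f^{-1}|_w-|f|_w \]
defines a homogeneous quasi-morphism on $G$.
\end{lemma}

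\begin{proof}
We may assume $w=(x,y)$ with $x\neq y$. Let $z_0,\dots,z_m$ be the vertices of a $d_w$-shortest path. Then $d(z_i,z_{i+1})\leqslant d(x,y)$, and $d(z_i,z_j)\geqslant d_w(z_i,z_j)\geqslant(j-i)/2$ for $i<j$. So $(z_i)$ is a quasi-geodesic, with constants depending only on $w$. By the Morse lemma, there is $C_w$ such that for every vertex $z$ on a geodesic from $a$ to $b$,
\begin{equation}\label{eq:additive}
0\leqslant d_w(a,z)+d_w(z,b)-d_w(a,b)\leqslant C_w.
\end{equation}

If $|f|=0$, continuity at $f$ follows from $0\leqslant|\cdot|_w\leqslant|\cdot|$. Suppose $|f|>0$. For $g$ in some neighborhood $U$ of $f$, the orbits $(g^n\alpha)$ are quasi-geodesics with uniform constants. Put $u_n(g)=d_w(\alpha,g^n\alpha)$. By~\eqref{eq:additive} and the Morse lemma, there is $C$ such that $|u_{n+m}-u_n-u_m|\leqslant C$ on $U$. Hence $|g|_w$ differs from $u_n(g)/n$ by at most $C/n$ on $U$. For each $n$, \eqref{eq:near} gives $|u_n(g)-u_n(f)|\leqslant2$ near $f$. Continuity follows.

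Now put $\Delta(a,b)=d_w(b,a)-d_w(a,b)$. This function is invariant, antisymmetric, and Lipschitz in each variable. Given a geodesic triangle with vertices $a,b,c$, choose a vertex $z$ uniformly close to its three sides. By~\eqref{eq:additive}, $\Delta(a,b)$ is uniformly close to $\Delta(a,z)-\Delta(b,z)$, and likewise for the other sides. So $\Delta(a,b)+\Delta(b,c)+\Delta(c,a)$ is uniformly bounded. Therefore $f\mapsto\Delta(\alpha,f\alpha)$ is a quasi-morphism, and its homogenization is $q_w$.
\end{proof}

We recall why \emph{every} homogeneous quasi-morphism $q$ on $G$ is continuous; the argument is due to Kotschick, see~\cite{BHW}. Every map near the identity is a product of a bounded number of maps supported in disks~\cite{EK}, and each of these is a commutator. So $q$ is bounded near the identity. If $D(q)$ is its defect, the inequality $n|q(f)-q(g)|\leqslant|q(f^ng^{-n})|+D(q)$ then gives continuity.

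\subsection{Recognizing an axis}
Let $\varphi$ be reduced, and write $\alpha_k=\varphi^k\alpha$ as before. For each $n\geqslant1$, choose $w_n=(x_n,y_n)\in\cW$ with $d(x_n,\alpha_0)\leqslant1$ and $d(y_n,\alpha_n)\leqslant1$. We have
\[ n|\varphi|_{w_n}\leqslant d_{w_n}(\alpha_0,\alpha_n)\leqslant\tfrac12d(\alpha_0,\alpha_n)+3, \]
and therefore
\begin{equation}\label{eq:gain}
|\varphi|_{w_n}<|\varphi|\quad\text{for all large }n.
\end{equation}
This property almost characterizes $\varphi$.

\begin{proposition}\label{prop:recognize}
Let $g_n\in G$, where $n$ ranges over an infinite set of positive integers. Suppose that $|g_n|$ converges to some $\tau\in(0,\infty)$, and that $|g_n|_{w_n}<|g_n|$ for all $n$. Then, along a subsequence, some conjugates of the $g_n$ converge to a map $e\in G$ such that $e^a=\varphi^b$ for some integers $a,b\geqslant1$.
\end{proposition}

\begin{proof}
By~\eqref{eq:min}, there are vertices $z_n$ such that $d(z_n,g_nz_n)$ is bounded. The orbits $(g_n^jz_n)_{j\in\Z}$ are then quasi-geodesics with uniform constants.

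Fix $n$. For $m$ large enough, the vertices $u=z_n$ and $v=g_n^mz_n$ satisfy $d_{w_n}(u,v)<d(u,v)$. The function
\[ t(z)=\tfrac12\bigl(d(u,z)-d(v,z)\bigr) \]
is $1$-Lipschitz, and $t(v)-t(u)=d(u,v)$. So along some step of a $d_{w_n}$-shortest path from $u$ to $v$, the function $t$ increases by more than the length of the step. This step must be a shortcut, from $hx_n$ to $hy_n$ for some $h\in G$. Replacing $g_n$ by $h^{-1}g_nh$ and $z_n$ by $h^{-1}z_n$, we may assume $h=\mathrm{id}$. We obtain
\[ d(u,y_n)+d(x_n,v)-d(u,x_n)-d(y_n,v)>d(x_n,y_n). \]
In a tree, the left-hand side is twice the signed length of the overlap of the oriented segments $[u,v]$ and $[x_n,y_n]$. By tree approximation, these geodesics stay uniformly close, in the same direction, over a length at least $d(x_n,y_n)/2$ minus a constant. This length tends to infinity with $n$.

We now apply the Morse lemma to both geodesics. We center the overlap by conjugating $g_n$ by a power of $\varphi$ and moving $z_n$ along its orbit. This gives a constant $B$ and integers $k_n\to\infty$ such that:
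\begin{itemize}
\item every $\alpha_k$ with $|k|\leqslant k_n$ is within distance $B$ of the $g_n$-orbit of $z_n$;
\item $d(\alpha_0,z_n)\leqslant B$, and $d(\alpha_{k_n},g_n^{j_n}z_n)\leqslant B$ for some $j_n\to+\infty$.
\end{itemize}
The first point gives $d(g_n\alpha_k,\alpha_k)\leqslant2B+d(z_n,g_nz_n)$ for $|k|\leqslant k_n$. We apply Proposition~\ref{prop:compact} with $\psi=\varphi$ and $h_n=g_n$. A subsequence of $(g_n)$ converges to some $e$, which lies in $E(\varphi)$ by~\eqref{eq:near}. By Proposition~\ref{prop:cyclic}, $e^a=\varphi^b$ for some $a\geqslant1$ and $b\in\Z$. Since $|e|=\tau>0$, we have $b\neq0$.

It remains to find the sign of $b$. By the second point and the Morse lemma, the vertices $g_n^j\alpha$, for $0\leqslant j\leqslant j_n$, are uniformly close to the ray $(\alpha_k)_{k\geqslant0}$. By~\eqref{eq:near}, so are the vertices $e^j\alpha$ for all $j\geqslant0$. Hence $b>0$.
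\end{proof}

\subsection{Completeness of the invariants}
In the three proofs below, $\varphi$ is the essential factor of $f$. By Proposition~\ref{prop:factor}, all continuous conjugacy invariants agree on $f$ and $\varphi$.

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
The implication $(3)\Rightarrow(1)$ is clear, and $(1)\Rightarrow(2)$ follows from the continuity of the invariants.

Assume (2). We must show that the distance from $\varphi$ to the conjugacy class of $g_n$ tends to zero. As (2) passes to subsequences, it is enough to prove this along one subsequence. By~\eqref{eq:gain} and (2), we can choose an increasing sequence $(n_j)$ such that $|g_{n_j}|_{w_j}<|g_{n_j}|$ for all large $j$. By Proposition~\ref{prop:recognize}, after extraction, some conjugates of the $g_{n_j}$ converge to a map $e$ with $e^a=\varphi^b$ and $a,b\geqslant1$. Continuity gives $|e|=|\varphi|$, so $a=b$. On the torus it also gives $\rho(e)=\rho(\varphi)$. By Corollary~\ref{cor:unique}, $e=\varphi$.
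\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:factor} gives $(3)\Rightarrow(2)$, and $(2)\Rightarrow(1)\Rightarrow(4)$ follow from continuity. Assume (4). Then $|g|=|f|>0$, so $g$ has an essential factor $\psi$, with the same invariants as $g$. Theorem~\ref{thm:conv}, applied to the constant sequence $\psi$, shows that $\varphi$ is a limit of conjugates of $\psi$. By Corollary~\ref{cor:closed}, they are conjugate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qm}]
The group $G$ is perfect. By Bavard duality~\cite{Bavard}, $f$ has positive stable commutator length if and only if some homogeneous quasi-morphism is nonzero at $f$. If a positive power of $\varphi$ is conjugate to its inverse, all homogeneous quasi-morphisms vanish at $\varphi$, hence at $f$. By Corollary~\ref{cor:unique}, this can only happen on the torus. From now on we assume it does not happen.

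We claim that $|\varphi^{-1}|_{w_n}=|\varphi|$ for all large $n$. Otherwise, Proposition~\ref{prop:recognize} gives conjugates of $\varphi^{-1}$ converging to a map $e$ with $e^a=\varphi^b$ and $a,b\geqslant1$. Comparing translation lengths, we get $a=b$. So $\varphi^a$ is a limit of conjugates of $\varphi^{-a}$. Both maps are reduced, hence they are conjugate by Corollary~\ref{cor:closed}. This contradiction proves the claim.

Together with~\eqref{eq:gain}, the claim gives $q_{w_n}(f)=q_{w_n}(\varphi)>0$ for large $n$. So $f$ has positive stable commutator length.

Suppose that $q(g)=q(f)$ for every homogeneous quasi-morphism $q$, and that $\rho(g)=\rho(f)$ if $\Sigma=\T^2$. For large $n$ we have $q_{w_n}(g)>0$, so
\[ |g|_{w_n}<|g^{-1}|_{w_n}\leqslant|g|. \]
In particular $|g|>0$. By Proposition~\ref{prop:recognize}, some conjugates of $g$ converge to a map $e$ with $e^a=\varphi^b$ and $a,b\geqslant1$. For large $n$ we have $q_{w_n}(e)=q_{w_n}(g)=q_{w_n}(\varphi)\neq0$, so $a=b$. On the torus, $\rho(e)=\rho(g)=\rho(\varphi)$. By Corollary~\ref{cor:unique}, $e=\varphi$, and so $g$ is weakly conjugate to $f$. The converse follows from the continuity of the invariants.
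\end{proof}

\subsection{Some consequences}

\begin{proof}[Proof of Corollary~\ref{cor:Polish}]
Put $X=\{[f]:|f|>0\}$. By Theorems~\ref{thm:main} and~\ref{thm:conv}, the invariants $|\cdot|_w$, together with $\rho$ on the torus, embed $X$ in a separable metrizable space.

For an integer $M\geqslant1$, let $F_M$ be the set of $h\in G$ for which some continuum of $\tS$ of diameter at least $1/M$ has all its iterates of diameter at most $M$. Taking Hausdorff limits, we see that $F_M$ is closed. The set $\mathcal R$ of reduced maps equals $\{|\cdot|>0\}\smallsetminus\bigcup_MF_M$. It is a $G_\delta$ subset of $G$, hence a Polish space.

The projection $\mathcal R\to X$ is continuous and onto, and its fibers are the conjugacy classes. It is open: by Theorem~\ref{thm:conv}, if $\varphi\in\mathcal R$, every sequence converging to $[\varphi]$ in $X$ lifts to a sequence converging to $\varphi$ in $\mathcal R$. So $X$ is homeomorphic to $\mathcal R/G$. Finally, by Sierpi\'nski's theorem~\cite[Theorem~8.19]{Kechris}, a separable metrizable space which is a continuous open image of a Polish space is Polish.
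\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:roots}]
Let $\varphi$ be the essential factor of $f$. By Proposition~\ref{prop:cyclic}, the group $E(\varphi)$ is countable. Choose $\tau>0$ which is not the translation length of any of its elements.

If the statement fails, there are maps $g_n$ with $[g_n]\to[f]$, and maps $h_n$ commuting with a positive power of $g_n$, such that $|h_n|>0$ and $|h_n|\to0$. By Theorem~\ref{thm:conv}, after conjugating both maps we may assume $g_n\to\varphi$. Replacing $h_n$ by a suitable power, we may assume instead that $|h_n|\to\tau$.

By~\eqref{eq:min}, choose vertices $z_n$ such that $d(z_n,h_nz_n)$ is bounded. For large $n$, the $h_n$-orbit of $z_n$ and the $g_n$-orbit of $\alpha$ are quasi-geodesics with uniform constants. They have the same pair of endpoints, because $h_n$ commutes with a power of $g_n$. By the Morse lemma, $d(h_ng_n^k\alpha,g_n^k\alpha)$ is bounded independently of $n$ and $k$. By~\eqref{eq:near} and Proposition~\ref{prop:compact}, a subsequence of $(h_n)$ converges to an element of $E(\varphi)$. Its translation length is $\tau$, a contradiction.

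Finally, if $h^p=g^q$, then $h$ commutes with $g^q$ and $|h|=\frac qp|g|$. Shrinking $U$ so that $|g|>0$ on it, we get $p/q\leqslant|g|/\varepsilon$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bavard} C. Bavard, \emph{Longueur stable des commutateurs}, Enseign. Math. 37 (1991), 109--150.

\bibitem{BF} M. Bestvina and K. Fujiwara, \emph{Bounded cohomology of subgroups of mapping class groups}, Geom. Topol. 6 (2002), 69--89.

\bibitem{BHMMW} J. Bowden, S. Hensel, K. Mann, E. Militon and R. Webb, \emph{Rotation sets and actions on curves}, Adv. Math. 408 (2022), 108579.

\bibitem{BHW} J. Bowden, S. Hensel and R. Webb, \emph{Quasi-morphisms on surface diffeomorphism groups}, J. Amer. Math. Soc. 35 (2022), 211--231.

\bibitem{BHW2} J. Bowden, S. Hensel and R. Webb, \emph{Towards the boundary of the fine curve graph}, arXiv:2402.18948.

\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

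\bibitem{Choi} I. Choi, \emph{Metric weak proper discontinuity for pseudo-Anosov maps}, arXiv:2506.21214.

\bibitem{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem{Daverman} R. Daverman, \emph{Decompositions of manifolds}, Academic Press, 1986.

\bibitem{EK} R. Edwards and R. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971), 63--88.

\bibitem{FHL} F. Fanoni, S. Hensel and F. Le Roux, \emph{Approximating stable translation lengths on fine curve graphs}, arXiv:2601.03412.

\bibitem{FLP} A. Fathi, F. Laudenbach and V. Po\'enaru, \emph{Travaux de Thurston sur les surfaces}, Ast\'erisque 66--67 (1979).

\bibitem{Fujiwara} K. Fujiwara, \emph{The second bounded cohomology of a group acting on a Gromov-hyperbolic space}, Proc. London Math. Soc. 76 (1998), 70--94.

\bibitem{GT1} A. Garc\'ia-Sassi and F. Tal, \emph{Fully chaotic conservative models for some torus homeomorphisms}, arXiv:2404.02341.

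\bibitem{GT2} A. Garc\'ia-Sassi and F. Tal, \emph{Essential factors for surface homeomorphisms}, arXiv:2610.16743.

\bibitem{GM} P.-A. Guih\'eneuf and E. Militon, \emph{Hyperbolic isometries of the fine curve graph of higher genus surfaces}, arXiv:2311.01087.

\bibitem{Handel} M. Handel, \emph{Global shadowing of pseudo-Anosov homeomorphisms}, Ergodic Theory Dynam. Systems 5 (1985), 373--377.

\bibitem{HL} S. Hensel and F. Le Roux, \emph{Rotation sets and axes in the fine curve graph for torus homeomorphisms}, arXiv:2509.26156.

\bibitem{Kechris} A. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.

\bibitem{LPSW} F. Le Roux, A. Passeggi, M. Sambarino and M. Wolff, \emph{A note on weak conjugacy for homeomorphisms of surfaces}, arXiv:2407.01042.

\bibitem{MM} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I: hyperbolicity}, Invent. Math. 138 (1999), 103--149.

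\bibitem{MZ} M. Misiurewicz and K. Ziemian, \emph{Rotation sets and ergodic measures for torus homeomorphisms}, Fund. Math. 137 (1991), 45--52.

\bibitem{MoZi} D. Montgomery and L. Zippin, \emph{Topological transformation groups}, Interscience, 1955.

\bibitem{Pardon} J. Pardon, \emph{The Hilbert--Smith conjecture for three-manifolds}, J. Amer. Math. Soc. 26 (2013), 879--899.

\bibitem{Strebel} K. Strebel, \emph{Quadratic differentials}, Springer, 1984.

\end{thebibliography}

\end{document}
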